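\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tchi}{\widetilde{\chi}}
\newcommand{\dtimes}{d^\times\!}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
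\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{A limit formula at one real place\\ and the heights of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K/F$ be a CM quadratic extension, and $X$ a compact ball quotient
of any dimension defined by a hermitian form over $K$.
We compute the arithmetic self-intersection of the canonical bundle of $X$
at a single archimedean place, modulo logarithms of algebraic numbers.
It is given by partial derivatives of Shintani zeta functions,
hence by values of Barnes' multiple gamma functions.
The main tool is a limit formula for an Eisenstein series over $F$
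which is differentiated at one real place only.
As an application, we evaluate the Quillen metric when $X$ is a surface.
\end{abstract}

\section{Introduction}
Kronecker's limit formula states that, for $y=\im z>0$,
\[\sum_{(c,d)\neq(0,0)}\frac{y^s}{|cz+d|^{2s}}
=\frac{\pi}{s-1}+2\pi(\gamma-\log2)
-\frac{\pi}{12}\log\bigl(y^{12}|\Delta(z)|^2\bigr)+O(s-1).\]
Its arithmetic force comes from the fact that $\Delta$ is an algebraic
section of a line bundle. At imaginary quadratic points it gives the
Chowla--Selberg formula. Integrated over the modular curve, it expresses the
height of that curve by $\zeta'(-1)/\zeta(-1)$ (Bost, K\"uhn \cite{Kuhn}).

Yamamoto \cite{Yam06}, following Hecke and Asai, extended the analytic side
of this picture to every quadratic extension $K/F$ of number fields.
For a general base field, however, the function which replaces
$\log|\Delta|$ is not the logarithm of a modular form.
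A new phenomenon also appears. If $F$ is totally real, the derivative of an
$L$-function of $F$ at a non-positive integer splits into a sum
\begin{equation}\label{eq:split}
L'=\sum_{v\mid\infty}L^{(v)}
\end{equation}
over the real places. For $s=0$ this goes back to Shintani;
see Yoshida \cite{Yoshida} and Yamamoto \cite{Yam10}.
Yoshida conjectured that the individual terms at $s=0$ are logarithms of CM periods.
One would like to know what each term of (\ref{eq:split}) measures.

The known height formulas concern the whole sum. They were proved for Shimura curves
by Kudla--Rapoport--Yang \cite{KRY} and Yuan \cite{Yuan}, and in higher dimension
by H\"ormann \cite{Hor} and Bruinier--Howard \cite{BH} over $\Q$.
See Guo \cite{Guo} for unitary groups over totally real fields,
and Maillot--R\"ossler \cite{MR} for the general conjecture.
Such a formula adds up invariants of all the conjugates of a variety,
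and in general does not determine that of any one complex manifold.
For curves attached to triangle groups, where $F$ is abelian over $\Q$,
explicit formulas are given by Andreasson--Berman \cite{AB} and Kalvin \cite{Kalvin}.

In this paper we give a geometric meaning to the individual terms
$L^{(v)}(-n,\eta^{n+1})$ for all $n\geq1$, where $\eta$ is the character
of an arbitrary CM quadratic extension $K/F$ with $F\neq\Q$. Put
\[\Lambda:=\{\log|\alpha|\mid\alpha\in\Qb^\times\},\]
a $\Q$-subspace of $\R$. Let $Y$ be a projective variety of dimension $d$ over
$\Qb\subset\C$, and $M$ a line bundle on $Y$ with a smooth metric on $Y(\C)$.
Its \textit{height at the given place}, $h(Y,M)\in\R/\Lambda$, is defined by
additivity on cycles and the recursion
\begin{equation}\label{eq:height}
h(Y,M)=h(\dv s,M)-\int_{Y(\C)}\log\|s\|^2\,c_1(M)^d,
\end{equation}
where $s\neq0$ is any rational section over $\Qb$.
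This is the arithmetic intersection number of \cite{GS90}, formed with
one embedding and its conjugate.

\begin{thm}[=Theorem \ref{thm:main}]
Let $V$ be a hermitian space over $K$ of signature $(n,1)$ at a real place $v$ of
$F\neq\Q$, and positive definite at the other places.
Let $X$ be a smooth arithmetic quotient of the associated $n$-ball,
and $\omega_X$ its canonical bundle with the K\"ahler--Einstein metric. Then
\[\frac{h(X,\omega_X)}{(n+1)\deg\omega_X}\equiv
-\sum_{j=1}^n\biggl(2\,\frac{L^{(v)}(-j,\eta^{j+1})}{L(-j,\eta^{j+1})}
+1+\frac12+\dots+\frac1j\biggr)\pmod\Lambda.\]
\end{thm}
The definition of $L^{(v)}$ is in \ref{subsec:Lv}, and the metric is normalized
in \ref{subsec:ball}. The quotients $L^{(v)}/L$ are rational combinations of
logarithms of Barnes multiple gamma values with parameters in $F$
(Remark \ref{rem:Barnes}). In particular, the left side depends only on $n$
and on $K\subset\C$. We do not determine the algebraic number hidden in the
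congruence, and the method is limited to the characters $\eta^{j+1}$.
It does not prove the general conjectures of Yoshida or Stark.

\bigbreak

In \S2 we construct a modular form which plays the part of the derivative at $v$
of a Hilbert Eisenstein series, and compute its constant term
(Theorem \ref{thm:limit}). The units of $F$ prevent the series from being deformed
at one place. We restrict to the diagonal and cancel the obstruction by an
integral over the walls of a Shintani fan. This uses ideas from the theory of
Eisenstein cocycles (Sczech \cite{Sczech}, Bergeron--Charollois--Garc\'ia \cite{BCG})
and the smoothing of Cassou-Nogu\`es \cite{CN}. Modular forms with logarithmic
coefficients were attached to real quadratic fields by Charollois--Li \cite{CL}.

In \S3 we prove the height formula and give two applications.
The induction along special divisors follows \cite{Hor,BH}.
The Green function is that of Kudla \cite{Kudla}, the modularity of a difference
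of Green functions is an idea of Ehlen--Sankaran \cite{ES}, and the final
separation of weights is in the spirit of the pseudo-theta series used in \cite{Yuan}.

\subsection{Notation}
Throughout, $F$ is totally real of degree $g\geq2$, and $K/F$, $\eta$, $v$ are as above.
We fix $K\subset\C$ above $v$. We write $F_\R=\R^g$, with components $x_w$,
trace $\Tr$, norm $\N$ and positive orthant $F_\R^+$.
The group of totally positive units is $U$.
For an integer $n\geq1$ we put
\[k:=n+1,\qquad\chi:=\eta^k,\qquad H_n:=1+\frac12+\dots+\frac1n.\]
The character $\chi$ is taken primitive, and is zero on non-integral ideals.
Recall that $L(-n,\chi)\in\Q^\times$. The sign $\equiv$ means congruence modulo
$\Lambda$. We let $r_+^j$ be $r^j$ for $r>0$ and $0$ otherwise.

For a $\Q$-vector space $W$, let $\cS(W)$ be the space of $\Q$-valued functions
which are supported on a lattice and periodic under a sublattice.
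We identify it with the corresponding space of functions on the finite adeles.

For $\tau$ in the upper half plane we put $y=\im\tau$ and $q^r=\e(r\tau)$,
where $\e(x)=e^{2\pi ix}$. A continuous function of $\tau$
\textit{has weight $j$} if it transforms with weight $j$ under some $\Gamma(N)$
and is $O(y^C+y^{-C})$ for some $C$. If it is also holomorphic, it is a modular form.
A \textit{$\Lambda$-series} is a series $\sum_{j\geq0}c_jq^{j/N}$,
convergent for $y>0$, with all $c_j\in\Lambda$.

\section{Shintani cones and the Eisenstein series}

\subsection{The derivative at a real place}\label{subsec:Lv}
Fix a $U$-invariant locally finite decomposition of $F_\R^+$ into a fan of
relatively open rational simplicial cones, with finitely many orbits \cite{AMRT}.
We call the cones of dimension $g$ \textit{chambers}, and those of dimension $g-1$
\textit{walls}. Let $D$ be the union of a set of representatives of all orbits.
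Fix also representatives $\frc$ of the narrow ideal classes.

\begin{defn}
Write a fractional ideal uniquely as $\fra=x\frc$ with $x\in D$, and put
$|\fra|_v:=x_v\N(\frc)^{1/g}$. We define
\[L^{(v)}(s,\chi):=-\sum_\fra\chi(\fra)\log|\fra|_v\,\N(\fra)^{-s}.\]
A \textit{modification} of $\chi$ is a function
$\tchi(\fra)=\sum_\frb e_\frb\chi(\fra\frb^{-1})$, where the sum is finite and
$e_\frb\in\Q$. We define $L(s,\tchi)$ and $L^{(v)}(s,\tchi)$ by the same series
with $\tchi$ in place of $\chi$.
\end{defn}
Since $\prod_v|\fra|_v=\N(\fra)$, the relation (\ref{eq:split}) holds.

\begin{lem}\label{lem:Lv}
These functions are meromorphic on $\C$ and regular at $s=-n$. The class
\[Z_n:=L^{(v)}(-n,\chi)/L(-n,\chi)\in\R/\Lambda\]
does not depend on the choices, and $L^{(v)}(-n,\tchi)\equiv L(-n,\tchi)Z_n$
for every modification $\tchi$.
\end{lem}
\begin{proof}
By Shintani \cite{Shintani}, the sum of $f(x)\N(x)^{-s}$ over a rational simplicial cone
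in $F_\R^+$, with $f\in\cS(F)$, is meromorphic on $\C$ and has a rational value at $s=-n$.
For fixed $\frb$ and $\frc$, the difference $\log|x\frc\frb|_v-\log|x\frc|_v$ takes
finitely many values on $D$. They lie in $\Lambda$, and the level sets are finite unions of
such cones. Hence
\begin{equation}\label{eq:modif}
L^{(v)}(s,\tchi)=\Bigl(\sum_\frb e_\frb\N(\frb)^{-s}\Bigr)L^{(v)}(s,\chi)+r(s),
\end{equation}
with $r$ meromorphic and $r(-n)\in\Lambda$. A change of $D$ or of the $\frc$
has the same kind of effect.

Now take a large prime $\ell$ which splits completely in $F$, a prime $\frl\mid\ell$, and
$\tchi(\fra)=\chi(\fra)(1-\ell\one_{\frl\mid\fra})$.
Expand the last factor in the non-trivial additive characters modulo $\frl$.
Then $\sum_{x\in D}\tchi(x\frc)e^{-\Tr(cx)}$ becomes a finite combination of terms
$e^{-\Tr(cx_0)}\prod_i(1-\zeta_ie^{-\Tr(ca_i)})^{-1}$, with $x_0,a_i\in F_\R^+$ and
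roots of unity $\zeta_i\neq1$. This is a Schwartz function of $c$ on the closed orthant.
By Mellin transform, $\sum_{x\in D}\tchi(x\frc)\prod_wx_w^{-s_w}$ is entire in $(s_w)$.
So $L^{(v)}(s,\tchi)$ is entire for this $\tchi$.
As $1-\chi(\frl)\ell^{n+1}\neq0$, all assertions follow from (\ref{eq:modif}).
\end{proof}

\begin{rem}\label{rem:Barnes}
For the last $\tchi$, the number $L^{(v)}(-n,\tchi)$ is congruent to the derivative at $s=0$ of
\[\sum_\frc\N(\frc)^n\sum_{x\in D}\tchi(x\frc)\N(x)^nx_v^{-s}.\]
Write $x=x_0+\sum m_ia_i$ on each cone, and expand $\N(x)^n$ in the products
$\prod_i\binom{m_i+r_i}{r_i}$. The series becomes a rational combination of Barnes zeta
functions, in which the period $a_{i,v}$ is repeated $r_i+1$ times.
Thus $\exp Z_n$ is, up to an algebraic factor, a product of rational powers of
multiple gamma values.
\end{rem}

\subsection{The Eisenstein series}
For a chamber $\sigma$, let $a_1,\dots,a_g\in O_F$ be its primitive generators.
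We write $x=\sum x_ia_i$ and $l_i(z)=\Tr(a_iz)$.

\begin{defn}
A function $f\in\cS(F^2)$ is \textit{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $f(\eps c,\eps^{-1}x)=f(c,x)$ for $\eps\in U$.
\item[(A2)] For each chamber $\sigma\subset D$ and each $i$, we have $f(c,x)=0$ if $x_i=0$.
\item[(A3)] For the same $\sigma$ and $i$, if $l_i(c)=0$, then the periodic function
$r\mapsto f(c,x+ra_i)$ on $\Q$ has mean zero for every $x$.
\item[(A4)] There is a modification $\tchi$ of $\chi$ such that
$f(0,x)=\sgn(\N x)^k\sum_\frc\N(\frc)^n\tchi(x\frc)$ for $x\neq0$.
\end{itemize}
\end{defn}
For the rest of this section $f$ is admissible. Define $f^*$ by the Poisson formula
\[\sum_{d\in F}f^*(c,d)\Phi(d)=\sum_{x\in F}f(c,x)\int_{F_\R}\Phi(r)\e(-\Tr(xr))\,dr.\]
Then $f^*(\eps c,\eps d)=f^*(c,d)$, and (A3) says that $f^*(c,d)=0$ when $l_i(c)=l_i(d)=0$.

Let $P$ be the space of positive definite symmetric $g\times g$ real matrices.
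The group $U$, viewed as diagonal matrices, acts by $A\mapsto\eps A\eps$.
We write $A[z]={}^t\bar zAz$.
For $z\in\C^g$, let $\alpha(z,y)$ be the pull-back of
\[(-2\pi i)^{-gk}\,\N(\xi)^ne^{-\Tr(\xi z)}\,d\xi_1\wedge\dots\wedge d\xi_g\]
by the map $P\ni A\mapsto\xi=\pi A\bar z/y\in\C^g$.
It is closed, being the pull-back of a holomorphic form of top degree. Put
\[\Theta_c:=\sum_{d\in F}f^*(c,d)\,\alpha(c\tau+d,y),\qquad\Theta:=\sum_{c\in F}\Theta_c.\]
We have $\eps^*\Theta_c=\Theta_{\eps c}$. A modular substitution with automorphy factor $j$
permutes the pairs $(c,d)$ and replaces $(z,\xi)$ by $(z/j,j\xi)$.
Hence $\Theta$ transforms with weight $gk$ under some $\Gamma(N)$.

For $0\leq\lambda\leq1$ and $u=\sum u_ia_i$ in the closure of a chamber $\sigma$, $u\neq0$, put
\[A(\lambda,u):=(1-\lambda)\N(u)^{-1/g}\operatorname{diag}(u_w^2)
+\lambda\sum_iu_i\,a_i\,{}^ta_i.\]
This is a continuous $U$-equivariant map on $[0,1]\times F_\R^+$, homogeneous of degree $1$ in $u$.
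For $\lambda=0$ it is an orientation preserving diffeomorphism onto the positive diagonal matrices.
We pull back forms by this map without changing the notation. On $[0,1]\times\bar\sigma$ we have
\[A[z]\asymp\sum_i\mu_i|l_i(z)|^2,\qquad A^{-1}[x]\asymp\sum_ix_i^2/\mu_i,\qquad
\mu_i:=(1-\lambda)|u|+\lambda u_i.\]
Put $T:=\max_i(\mu_i+\mu_i^{-1})$ and $Y:=y+y^{-1}$.

\begin{lem}\label{lem:decay}
There are $C,\delta>0$ such that, for each chamber $\sigma\subset D$,
\[\sum_c|\Theta_c|\leq C(TY)^Ce^{-\delta T/Y}\quad\text{on }[0,1]\times\bar\sigma.\]
\end{lem}
\begin{proof}
Each term is a polynomial times $e^{-\pi A[z]/y}$, where $z=c\tau+d$.
By (A3), $|l_i(z)|\gg\min(1,y)$ for all $i$ on the support of $f^*$.
Using one half of the Gaussian for the summation, we get the bound
$C(TY)^C\exp(-\delta\max_i\mu_i/Y)$.

On the other hand, Poisson summation in $d$ writes $\Theta_c$ as a sum over $x$.
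Its terms are $f(c,x)e^{-\pi y(A[c]+A^{-1}[x])}$ times factors of polynomial growth in
$c,x,T,Y$. By (A2), $|x_i|\gg1$ for all $i$.
This gives the bound $C(TY)^C\exp(-\delta\max_i\mu_i^{-1}/Y)$.
The two bounds imply the lemma.
\end{proof}

Put $t(A):=\log A_{vv}$. For a chamber $\sigma\subset\eps D$ put $\nu(\sigma):=2\log\eps_v$,
so that $t-\nu$ is $U$-invariant. If a wall $\rho$ separates $\sigma$ and $\sigma'$,
orient it as a part of $\partial\sigma$ and put $\nu(\rho):=\nu(\sigma)-\nu(\sigma')$.
The chain $\nu(\rho)\rho$ does not depend on the order of $\sigma,\sigma'$,
and $\nu(\eps\rho)=\nu(\rho)$.

\begin{defn}
For a $g$-form $\theta$ on $P$, set
\[\cI(\theta):=\int_{\{0\}\times D}t\,\theta
-\sum_{\rho\bmod U}\nu(\rho)\int_{[0,1]\times\rho}\theta.\]
We define
\[E(\tau):=\int_{\{0\}\times D}\Theta,\qquad J(\tau):=\cI(\Theta).\]
\end{defn}
By Lemma \ref{lem:decay} these integrals converge, and $E$ and $J$ have weight $gk$.

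\begin{lem}\label{lem:Stokes}
For $c\neq0$ we have
\[\sum_{\eps\in U}\cI(\Theta_{\eps c})
=\int_{\{0\}\times F_\R^+}t\,\Theta_c-\sum_\sigma\nu(\sigma)\int_{\{1\}\times\sigma}\Theta_c,\]
where $\sigma$ runs through all chambers.
\end{lem}
\begin{proof}
The left side unfolds to
\[\sum_\sigma\int_{\{0\}\times\sigma}(t-\nu(\sigma))\Theta_c
-\sum_\rho\nu(\rho)\int_{[0,1]\times\rho}\Theta_c.\]
Since $\Theta_c$ is closed and decays rapidly as $T\to\infty$, Stokes' theorem gives
\[\int_{\{1\}\times\sigma}\Theta_c-\int_{\{0\}\times\sigma}\Theta_c
=\int_{[0,1]\times\partial\sigma}\Theta_c.\]
Multiply by $\nu(\sigma)$ and sum, using
$\sum_\sigma\nu(\sigma)\partial\sigma=\sum_\rho\nu(\rho)\rho$.
The weights $\nu$ do no harm, because the proof of Lemma \ref{lem:decay}
allows any weight of polynomial growth in $c$.
\end{proof}

\subsection{The Fourier expansion}
Let $F^{(v)}$ be the set of $m\in F^\times$ with $m_w>0$ for all $w\neq v$.
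For $m\in F^{(v)}$ and real $u\neq0$, put
\begin{gather*}
a_f(m):=\sum_{\substack{(c,x)\bmod U\\cx=m}}f(c,x)\sgn(\N c)^k|\N x|^n,\\
\beta(u):=|u|^{-n}\int_0^\infty\bigl((u+r)_+^n-u_+^n\bigr)e^{-r}\frac{dr}r.
\end{gather*}

\begin{lem}\label{lem:flat}
For $c\neq0$, the integral of $t\,\Theta_c$ over $\{0\}\times F_\R^+$ is
\[\sum_{x:\,cx\in F^{(v)}}f(c,x)\sgn(\N c)^k|\N x|^n
\Bigl(\beta(4\pi yc_vx_v)+\one_{c_vx_v>0}\log\frac{x_v}{c_v}\Bigr)q^{\Tr(cx)}.\]
The integral of $\Theta_c$ is the same sum with the bracket replaced by $\one_{c_vx_v>0}$.
\end{lem}
\begin{proof}
As $k\geq2$, we may integrate term by term, and each integral is a product over the places.
In one variable,
\[\int_{A=0}^\infty A^s\xi^ne^{-\xi z}d\xi=\Gamma(k+s)(y/\pi)^sz^{-k}|z|^{-2s}.\]
Let $z=c\tau+d$ with $c>0$. Write $z^{-k-s}$ and $\bar z^{-s}$ as Laplace integrals.
Then the Fourier transform in $d$, divided by $(-2\pi i)^k\e(cx\tau)$, is
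\[\frac{(4\pi y)^s}{\Gamma(s)}\int_0^\infty(x+r)_+^{n+s}r^{s-1}e^{-4\pi cyr}dr
=x_+^n|x/c|^s+s|x|^n\beta(4\pi ycx)+O(s^2).\]
The case $c<0$ follows from $z\mapsto-z$.
We take the value at $s=0$ at the places $w\neq v$, the derivative or the value at $v$,
and apply Poisson summation. There is no term $x=0$, by (A2).
\end{proof}

\begin{lem}\label{lem:cone}
Let $\sigma\subset D$ be a chamber and $c\neq0$. Then $\int_{\{1\}\times\sigma}\Theta_c$
is a power series in $q^{1/N}$ with rational coefficients and of order $\gg|c|$,
where $N$ does not depend on $c$. If $c$ is totally positive, it is equal to
$\sum_{x\in\sigma}f(c,x)\N(x)^nq^{\Tr(cx)}$.
\end{lem}
\begin{proof}
For $\lambda=1$ we have $\xi=\sum\xi_i'a_i$ with $\xi_i'=\pi u_i\overline{l_i(z)}/y$,
and $\N(\xi)^n$ is a polynomial in the $\xi_i'$ over $\Q$.
The Jacobian $|\det(a_i)|$ cancels against that of the coordinates $l_i(d)$ in the Poisson formula.
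By (A2) and (A3), $f(c,\cdot)$ is a sum of products $\prod_if_i(x_i)$, where $f_i\in\cS(\Q)$,
$f_i(0)=0$, and $f_i$ has mean zero if $l_i(c)=0$.
So we are reduced to one variable.

For $j\geq0$, the series $R(q)=\sum_{x>0}f_i(x)x^jq^x$ is a rational function over $\Q$
of a root of $q$. It vanishes at $0$ and $\infty$, and it is regular at $1$ if $f_i$ has mean zero.
We claim that, for real $b$ and $z=b\tau+d$,
\[(-2\pi i)^{-j-1}\int_{u=0}^\infty\sum_df_i^*(d)\,\xi^je^{-\xi z}d\xi=R(q^b)
\qquad(\xi=\pi u\bar z/y),\]
provided that $f_i$ has mean zero when $b=0$. Indeed, the integral over $u>u_0$ is
$\sum_df_i^*(d)z^{-j-1}\Gamma(j+1,\pi u_0|z|^2/y)$.
For $b\neq0$ we let $u_0\to0$ and use Lipschitz's formula.
The case $b=0$ follows by continuity, the integral being uniformly convergent
as in Lemma \ref{lem:decay}.
Take $b=l_i(c)$, and note that only finitely many functions $f(c,\cdot)$ occur.
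\end{proof}

\subsection{The limit formula}
\begin{thm}\label{thm:limit}
Let $f$ be admissible, and put $a_0:=L(-n,\tchi)\in\Q$ and $\kappa_n:=2Z_n+H_n$.
The functions $E$ and $J$ have weight $gk$, and
\begin{align*}
E(\tau)&=a_0+\sum_{m\gg0}a_f(m)q^{\Tr m},\\
J(\tau)&=a_0(\log4\pi y+\gamma-\kappa_n)
+\sum_{m\in F^{(v)}}a_f(m)\beta(4\pi ym_v)q^{\Tr m}+(\text{a $\Lambda$-series}).
\end{align*}
\end{thm}
\begin{proof}
In each $U$-orbit in $F^\times$ choose $c$ with all $|c_w|$ comparable.
Lemmas \ref{lem:Stokes}, \ref{lem:flat} and \ref{lem:cone} show that the terms $c\neq0$
contribute the two sums over $m$, together with a $\Lambda$-series in the case of $J$.
It remains to treat $\Theta_0$.

Write $f_0=f(0,\cdot)$. For a \emph{real} vector $c\in F_\R$, put
\[\theta_c:=\sum_df^*(0,d)\,\alpha(ic+d,1),\qquad
I_0(c):=\int_{\{0\}\times D}\theta_c,\qquad I(c):=\cI(\theta_c).\]
The form $\Theta_0$ is the pull-back of $\theta_0$ by $A\mapsto A/y$, and our chains are cones.
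So $\Theta_0$ contributes $I_0(0)$ to $E$ and $I(0)+I_0(0)\log y$ to $J$.

By (A3), all $l_i(d)$ are non-zero on the support of $f^*(0,\cdot)$.
The proof of Lemma \ref{lem:decay} therefore gives
$|\theta_c|\ll(1+|c|)^Ce^{-\pi A[c]-\delta T}$, and here $A[c]\gg|c|^2/T$.
Thus $I_0$ and $I$ are continuous and rapidly decreasing. For such a function,
\[M(I,s):=\Bigl(\frac{(2\pi)^s}{\Gamma(s)}\Bigr)^g\int_{F_\R^+}I(c)\N(c)^s\dtimes c\]
is holomorphic for $\re s>0$ and tends to $I(0)$ as $s\to+0$.
Moreover, it depends only on $\sum_\eps I(\eps c)$.

The proofs of the three lemmas apply to $\theta_c$ for $c\in F_\R^+$.
Let $D^+=D$, and let $D^-$ be a fundamental domain for $U$ in the orthant which is negative only at $v$.
We find that $I(c)$ has the same sum over $U$ as
\[\sum_{x\in D^+\cup D^-}f_0(x)|\N x|^ne^{-2\pi\Tr(cx)}
\Bigl(\beta(4\pi c_vx_v)+\one_{x_v>0}\log\frac{x_v}{c_v}\Bigr).\]
Here the terms with $\nu(\sigma)$ in Lemma \ref{lem:Stokes} have been absorbed by the identity
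$\log\frac{(\eps x)_v}{c_v}-2\log\eps_v=\log\frac{x_v}{(\eps c)_v}$. Put
\[L^\pm(s):=\sum_{x\in D^\pm}f_0(x)|\N x|^{n-s},\qquad
Z(s):=\sum_{x\in D}f_0(x)\N(x)^{n-s}\log x_v.\]
For large $\re s$, termwise integration gives $M(I_0,s)=L^+(s)$ and
\begin{equation}\label{eq:Mellin}
M(I,s)=2Z(s)+L^+(s)\Bigl(\log2\pi-\frac{\Gamma'}{\Gamma}(s)+b^+(s)\Bigr)+L^-(s)b^-(s),
\end{equation}
where
\[b^+(s)=\int_0^\infty\frac{(u+1)^n-1}{u}\frac{du}{(1+2u)^s},\qquad
b^-(s)=\int_0^\infty\frac{u^n}{u+1}\frac{du}{(1+2u)^s}.\]
For a polynomial $p$, the continuation of $\int_0^\infty p(u)(1+2u)^{-s}du$ has the value
$-\int_{-1/2}^0p(u)du$ at $s=0$. Also
$\int_0^\infty(1+2u)^{-s}(1+u)^{-1}du=s^{-1}-\log2+O(s)$.
With $S=\sum_{j=1}^n2^{-j}/j$, this yields
\[b^+(0)=S-H_n,\qquad(-1)^kb^-(s)=-s^{-1}+\log2-S+O(s).\]

By (A4), each of $L^+(s)$ and $(-1)^kL^-(s)$ is the sum of the partial series of
$L(s-n,\tchi)$ over all narrow classes, each multiplied by some $\N(\frc)^s$.
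These partial series are rational at $s=0$.
Hence both functions have the value $a_0$ at $s=0$, and their derivatives there are congruent.
By Lemma \ref{lem:Lv}, $Z(0)\equiv-a_0Z_n$.
Since $-\Gamma'/\Gamma(s)=s^{-1}+\gamma+O(s)$, letting $s\to+0$ in (\ref{eq:Mellin}) gives
\[I_0(0)=a_0,\qquad I(0)\equiv a_0(-2Z_n+\log4\pi+\gamma-H_n).\qedhere\]
\end{proof}

\section{The height formula for hermitian spaces}

\subsection{Ball quotients}\label{subsec:ball}
Let $V$ be a hermitian space over $K$ of signature $(n,1)$ at $v$ and positive definite elsewhere.
Put $Q(x)=\langle x,x\rangle$. Since $g\geq2$, we have $Q(x)\in F^{(v)}$ for $x\neq0$.
Let $\B$ be the set of negative lines in $V\otimes_K\C$, and $X=\Gamma\backslash\B$
for a neat congruence subgroup $\Gamma\subset\mathrm{SU}(V)$.
Identify $\B$ with the unit ball in $\C^n$. We use the invariant metric for which
$dz_1,\dots,dz_n$ are orthonormal at the origin, and the induced metric on $\omega_X$.

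A subspace of $V$ which is not positive definite at $v$ defines a smaller ball quotient
mapping to $X$. Lines give the \textit{$K$-points} of $X$.
For $Q(x)\gg0$, the space $x^\perp$ gives a divisor $\B_x\subset\B$,
whose image is a \textit{special divisor}.
By the theory of canonical models, $X$ is a projective variety over $\Qb$,
and all these maps and all Hecke correspondences are defined over $\Qb$.

\begin{lem}\label{lem:p}
There is $p\in\R/\Lambda$ with the following property.
Let $z=Ke$ be a $K$-point and $0\neq x\in e^\perp$. Then every non-zero $\Qb$-rational covector
$\alpha$ at $z$ which is conormal to $\B_x$ satisfies $-\log\|\alpha\|^2\equiv p$.
The same $p$ serves for the smaller ball quotients of positive dimension,
and $h(z,\omega_X)=np$.
\end{lem}
\begin{proof}
Identify the tangent space at $z$ with $e^\perp\otimes\C$ by means of $e$.
The conormal line of $\B_x$ is defined over $\Qb$. It is spanned by
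$\alpha_x=\langle\cdot,x\rangle$, which has algebraic norm.
Apply this to $x$, $x'$ and $x+x'$. It follows that a single scalar makes all $\alpha_x$
rational over $\Qb$. So the class in question depends only on $z$, and it is unchanged
on passing to a smaller ball through $z$.

Any two $K$-points $Ke$, $Ke'$ lie in a plane, so to compare them we may assume $n=1$.
Complete $e$ and $e'$ to orthogonal bases $e,x$ and $e',x'$.
Comparing discriminants, we can rescale $x'$ so that $Q(x')/Q(e')=Q(x)/Q(e)$.
Then $(e,x)\mapsto(e',x')$ is a rational similitude with totally positive factor.
It defines a Hecke correspondence, which is a local isometry relating the two points.
The last assertion follows by taking an orthogonal basis of $e^\perp$.
\end{proof}

Write $M(c)$ for $M$ with $\|\cdot\|^2$ multiplied by $e^{-c}$.
Define a metrized $\Q$-line bundle $\cL$ by
\begin{equation}\label{eq:L}
\omega_X=\cL^{n+1}(np).
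\end{equation}
Its class in $\Pic(X_\C)_\Q$ is that of the tautological bundle, and $h(z,\cL)=0$ at all $K$-points.
Its restriction to a smaller ball quotient has the same class and curvature as
the bundle $\cL$ of that quotient. The metrics differ by a constant,
which lies in $\Lambda$, as we see at a $K$-point. Put
\[\Omega:=c_1(\cL),\qquad\deg X:=\int_X\Omega^n,\qquad\mathbf h(X):=h(X,\cL)/\deg X.\]
Means over $X$ are taken with respect to $\Omega^n$. By (\ref{eq:L}),
\begin{equation}\label{eq:omegaL}
\frac{h(X,\omega_X)}{(n+1)\deg\omega_X}=\mathbf h(X)+np.
\end{equation}
These quantities do not change under finite \'etale coverings.

\subsection{Green functions}
Let $\varphi=\bigotimes\varphi_\frp\in\cS(V)$ be invariant under $\Gamma$.
For $m\in F^{(v)}$, the divisor $\sum_{Q(x)=m}\varphi(x)\B_x$ descends to a $\Q$-divisor $Z(m)$ on $X$.
It is zero if $m_v<0$. We use two known results.

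The first is the modularity theorem of Yuan--Zhang--Zhang \cite[Theorem 1.3]{YZZ},
pulled back from the orthogonal Shimura variety of $(V,Q)$ (see also Liu \cite{Liu}).
For every linear map $\lambda\colon\Pic(X)_\Q\to\Q$, the series
\begin{equation}\label{eq:YZZ}
-\varphi(0)\lambda(\cL)+\sum_{m\gg0}\lambda(Z(m))q^{\Tr m}
\end{equation}
is the diagonal restriction of a Hilbert modular form of weight $k$.
So it is a modular form of weight $gk$.

The second is Siegel's formula. Fix a lattice in $V$, and normalize the Haar measures so that
its completions and the rings $O_\frp$ have volume $1$.
Let $W_\frp(m)$ be the density of the measure $Q_*(\varphi_\frp\,dx)$ on $F_\frp^\times$.
For $z=\C e\in\B$ put $R(x,z)=|\langle x,e\rangle|^2/|\langle e,e\rangle|$.

\begin{prop}\label{prop:Siegel}
There is a constant $C_V>0$ such that, with
$a(m):=C_V\prod_\frp|m|_\frp^{-n}W_\frp(m)$, the mean of
$\sum_{Q(x)=m}\varphi(x)\Phi(R(x,z))$ over $X$ is
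\[a(m)\,n|m_v|^{-n}\int_0^\infty\Phi(r)(m_v+r)_+^{n-1}dr.\]
This holds for $m\in F^{(v)}$ and any $\Phi$ for which the integral converges absolutely.
\end{prop}
\begin{proof}
By strong approximation, the mean is an integral over the adelic quotient of $\mathrm{SU}(V)$.
This group acts transitively on the quadric $Q=m$, locally and globally,
and both it and the stabilizer have Tamagawa number $1$ (Weil \cite{Weil}).
So the integral unfolds to the product of the local integrals over the quadric,
for the measure $dx/dQ$. At $\frp$ we get $W_\frp(m)$, and at $w\neq v$ a constant times $m_w^n$.
At $v$, the image of the measure under $R$ is a constant times $(m_v+r)_+^{n-1}dr$.
Now use the product formula.
\end{proof}

For a function $u$ on $X$, define $\square u$ by
$dd^cu\wedge\Omega^{n-1}=(\square u)\Omega^n$, where $dd^c=\frac i{2\pi}\partial\bar\partial$.
This is a multiple of the Laplacian. Following Kudla, put
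\[\xi_m(z):=\sum_{Q(x)=m}\varphi(x)\,\Gamma\bigl(0,4\pi yR(x,z)\bigr).\]
Since $\Gamma(0,r)=-\log r-\gamma+O(r)$, this is a Green function for $Z(m)$.
Away from $\B_x$ we have
\[dd^c\log R=\Omega,\qquad
d\log R\wedge d^c\log R\wedge\Omega^{n-1}=\frac{m_v+R}{nR}\,\Omega^n,\]
as one checks at the origin. Hence, away from $Z(m)$,
\[\square\xi_m=\cK_m:=\sum_{Q(x)=m}\varphi(x)\Bigl(\frac{4\pi y(m_v+R)}n-1\Bigr)e^{-4\pi yR}.\]
By Proposition \ref{prop:Siegel} and integration by parts,
\begin{equation}\label{eq:means}
\text{mean of }\cK_m=\one_{m_v>0}\,a(m),\qquad
\text{mean of }\xi_m=a(m)\beta(4\pi ym_v).
\end{equation}
In particular, $a(m)=\deg Z(m)/\deg X\in\Q$ for $m\gg0$.

Let $G_m$ be the Green function for $Z(m)$ with harmonic curvature form and mean zero.
Thus $G_m=0$ if $m_v<0$. The function $\xi_m-G_m$ is smooth on $X$.

\begin{prop}\label{prop:Xi}
For each $z\in X$, the two functions
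\begin{gather*}
-\varphi(0)+\sum_{m\gg0}a(m)q^{\Tr m},\\
\Xi(\tau,z):=\sum_{m\in F^{(v)}}\bigl((\xi_m-G_m)(z)-a(m)\beta(4\pi ym_v)\bigr)q^{\Tr m}
\end{gather*}
have weight $gk$.
\end{prop}
\begin{proof}
The Siegel theta series
$y_v\sum_x\varphi(x)e^{-4\pi y_vR(x,z)}\e\bigl(\sum_wQ(x)_w\tau_w\bigr)$
has weight $n-1$ at $v$ and weight $k$ at the other places.
Apply the raising operator $-\frac1n\bigl(2i\frac\partial{\partial\tau_v}+\frac{n-1}{y_v}\bigr)$
and restrict to the diagonal. We obtain
\[\cK(\tau,z)=-\varphi(0)+\sum_m\cK_m(z)q^{\Tr m},\]
which therefore has weight $gk$, uniformly in $z$. Its mean is the first function.

The $m$-th coefficient of $\Xi$ has mean zero by (\ref{eq:means}), and $\square$ maps it to
$\cK_m$ minus a constant. So $\Xi$ is the image of $\cK$ under the Green operator of $\square$.
This operator is bounded on continuous functions and does not involve $\tau$.
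\end{proof}

\subsection{Choice of the Schwartz functions}
Fix a $K$-point $z=Ke$, and write $V=V^+\oplus V^-$ with $V^+=e^\perp$ and $V^-=Ke$.
The space $V^+$ is totally positive definite. For $\varphi_i^+\in\cS(V^+)$, the series
$\vartheta_i=\sum_x\varphi_i^+(x)q^{\Tr Q(x)}$ is a modular form of weight $gn$
with rational coefficients.

\begin{prop}\label{prop:choice}
There are factorizable $\varphi_1^+,\varphi_2^+\in\cS(V^+)$ and $\varphi^-\in\cS(V^-)$
such that $\varphi_i=\varphi_i^+\otimes\varphi^-$ satisfy the following.
\begin{enumerate}
\item $\varphi_1(0)\neq0$, $\varphi_2(0)=0$ and $\vartheta_2\neq0$.
\item For $\varphi=\varphi_1$ and for $\varphi=\varphi_2$, there is an admissible $f$ with
$a_f(m)=a(m)$ for all $m\in F^{(v)}$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with local facts. By Weil's formula for Gauss integrals, the Fourier transform of $W_\frp$
is a multiple of $\chi_\frp(b)|b|^{-k}$ for large $|b|$. Since $W_\frp$ takes rational values,
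\[W_\frp(m)=u_1(m)\chi_\frp(m)|m|^n+u_2(m)\]
with $\Q$-valued Schwartz functions $u_1,u_2$ on $F_\frp$.
The number $A(\varphi_\frp):=u_2(0)=\lim_{m\to0}W_\frp(m)$ is linear in $\varphi_\frp$.
It is positive if $\varphi_\frp\geq0$ and $\varphi_\frp$ is non-zero at some isotropic vector
$x\neq0$, because $Q$ is a submersion there.

Consider Schwartz functions $f_\frp$ on $F_\frp^2$ with
$f_\frp(c/u,xu)=\chi_\frp(u)f_\frp(c,x)$ for $u\in O_\frp^\times$, and put
\[Tf_\frp(m):=\sum_{x\in F_\frp^\times/O_\frp^\times}f_\frp(m/x,x)\chi_\frp(m/x)|x|^{-n}.\]
The equation $Tf_\frp=|m|^{-n}W_\frp$ is always solved by
\[f_\frp(c,x)=u_1(cx)\chi_\frp(x)\one_{O_\frp^\times}(x)
+u_2(cx)\chi_\frp(c)\one_{O_\frp^\times}(c).\]
Call $\frp$ \textit{standard} if it is odd and unramified in $K$, the fixed lattice is self-dual
at $\frp$, and $\varphi_\frp$ is its characteristic function.
Then the usual formula for local densities gives the solution
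$(1-\chi(\frp)\N\frp^{-k})\one_{O_\frp^2}$. At standard primes we take $f_\frp=\one_{O_\frp^2}$,
and absorb the Euler factors in the constant $C_V$.
The resulting constant $C$ is rational. Indeed, its class modulo $\Q^\times$ does not depend on $\varphi$,
and for the characteristic function of a lattice, $a(m)$ is rational and non-zero for some $m\gg0$.

Choose finite ideles $t_\frc$ generating the ideals $\frc$, equal to $1$ at almost all primes.
Let $f'=\bigotimes f_\frp$ and $\chi_{\mathrm f}=\prod_\frp\chi_\frp$, and put
\[f(c,x):=2^{-g}C\sum_\frc f'(c/t_\frc,xt_\frc)\,\chi_{\mathrm f}(t_\frc)\N(\frc)^n.\]
Each fractional ideal is $x\frc$ for exactly $2^g$ pairs $(x,\frc)$ with $x\in F^\times/U$.
Also $\chi_{\mathrm f}(c)=\sgn(\N c)^k$ for $c\in F^\times$. Therefore $a_f(m)=a(m)$, and (A1) holds.
The function $f'(0,t)\chi_{\mathrm f}(t)$ depends only on the ideal of $t$.
Its local factor vanishes on $\frp^j$ for $j\ll0$, is multiplied by $\chi(\frp)$ when a large $j$
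increases by $1$, and agrees with that of $\chi$ for almost all $\frp$.
So it is a modification of $\chi$, and (A4) holds.

It remains to arrange (1), (A2) and (A3). Take the fixed lattice of the form $M^+\oplus M^-$,
and $\varphi^-=\one_{M^-}$. Choose two large primes $\ell\neq\ell'$ which split completely in $K$,
and primes $\frl\mid\ell$, $\frl'\mid\ell'$ of $F$.
We may assume that above $\ell\ell'$ the lattices are self-dual, the $t_\frc$ are $1$,
and the generators $a_i$ of the chambers in $D$ and their dual bases $a_i^\vee$ are units.

Let $\varphi_1^+=\one_{M^+}-\mu\one_{\frl'M^+}$, with $\mu\in\Q$ chosen so that
$A(\varphi_{1,\frl'})=0$. The positivity of $A$ shows that $\mu$ exists and $\mu>1$.
Thus $\varphi_1(0)\neq0$. Choose $x_0\neq0$ with $\varphi_1^+(x_0)\neq0$ and a prime $r\neq\ell,\ell'$,
and put $\varphi_2^+=\varphi_1^+\one_{x_0+r^jM^+}$.
For large $j$, the vector $x_0$ is the only one in the support with $\Tr Q(x)\leq\Tr Q(x_0)$.
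This gives (1).

For both $\varphi_1$ and $\varphi_2$ we now change the local solutions at two primes.
At $\frl'$, the function $u(m)=|m|^{-n}W_{\frl'}(m)$ is a Schwartz function, and we take
\[f_{\frl'}(c,x)=\ell'^{\,n}u(cx)\one_{\ord x=-1}.\]
If $f(c,x)\neq0$, then $x$ has order $-1$ at $\frl'$ and is integral at the other primes above $\ell'$.
Hence $x_i=\Tr(a_i^\vee x)\neq0$, which is (A2).
At $\frl$ we replace $\one_{O_\frl^2}$ by
\[f_\frl=(1-\ell^k)^{-1}\bigl(\one_{O_\frl\times O_\frl}
-\ell\,\one_{\frl^{-1}O_\frl\times\frl O_\frl}\bigr),\]
which has the same image under $T$. If $f(c,\cdot)\neq0$ and $l_i(c)=0$, then $c$ is integral at $\frl$,
by the same argument. So $f_\frl(c,\cdot)$ has mean zero on every coset of $O_\frl=\Z_\ell a_i$.
The factors at the other primes above $\ell$ are invariant under $x\mapsto x+\Z_\ell a_i$.
This gives (A3).
\end{proof}

\subsection{The height formula}
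\begin{thm}\label{thm:main}
Let $X$ be the quotient of $\B$ by a torsion-free lattice commensurable with $\Gamma$. Then
\[\frac{h(X,\omega_X)}{(n+1)\deg\omega_X}\equiv-\sum_{j=1}^n\kappa_j,
\qquad\kappa_j=2Z_j+H_j.\]
\end{thm}
\begin{proof}
The left side is a commensurability invariant. So we may assume that $X=\Gamma\backslash\B$,
with $\Gamma$ so small that it fixes the functions of Proposition \ref{prop:choice}.
By (\ref{eq:omegaL}) we must show that $\mathbf h(X)=-np-\sum_{j\leq n}\kappa_j$.
This holds in dimension $0$, where $X$ is a $K$-point.
By induction, all special divisors have the same normalized height
$\mathbf h'=-(n-1)p-\sum_{j<n}\kappa_j$. It is enough to prove that
\[\delta:=\mathbf h(X)-\mathbf h'+p+\kappa_n\]
is killed by every $\Q$-linear map $\rho\colon\R/\Lambda\to\Q$.
We apply $\rho$ to $q$-series with real coefficients term by term.

Let $\varphi=\varphi_i$ with $i=1$ or $2$. Let $M_m$ be the $\Q$-line bundle $\mathcal O(Z(m))$
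with the metric $-\log\|1\|^2=G_m$, and put $P_m:=h(z,M_m)$. We compute these numbers in two ways.

First, for a line bundle $M$ with a metric of harmonic curvature and a rational section $s$, consider
\[\frac1{\deg X}\Bigl(h(\dv s,\cL)-\int_X\log\|s\|^2\,\Omega^n\Bigr)-h(z,M).\]
The bracket is the arithmetic intersection number $M\cdot\cL^n$, so it does not depend on $s$.
The whole expression is unchanged when the metric is rescaled.
It therefore defines a linear map $\Pic(X)_\Q\to\R/\Lambda$.
Its value is $\mathbf h(X)$ on $\cL$, and $a(m)\mathbf h'-P_m$ on $Z(m)$.
By (\ref{eq:YZZ}) and the first function in Proposition \ref{prop:Xi},
\begin{equation}\label{eq:geom}
-\varphi(0)\rho(\mathbf h(X)-\mathbf h')-\sum_{m\gg0}\rho(P_m)q^{\Tr m}
\quad\text{has weight }gk.
\end{equation}

Secondly, the branches of $Z(m)$ through $z$ are the $\B_x$ with $x\in V^+$. Put
\[r(m):=\sum_{\substack{x\in V^+\\Q(x)=m}}\varphi(x),\qquad
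G_m^*:=\lim_{z'\to z}\Bigl(G_m(z')+\sum_{\substack{x\in V^+\\Q(x)=m}}\varphi(x)\log R(x,z')\Bigr).\]
After clearing denominators, take a local equation $u$ of $Z(m)$ at $z$ over $\Qb$.
Then $P_m\equiv\lim(G_m+\log|u|^2)$. The leading form of $u$ is an algebraic multiple of
$\prod_x\alpha_x^{\varphi(x)}$, where $\alpha_x$ is a $\Qb$-rational conormal of $\B_x$.
The leading form of $R(x,\cdot)$ is $m_v|\alpha_x|^2/\|\alpha_x\|^2$. So Lemma \ref{lem:p} gives
\begin{equation}\label{eq:PG}
G_m^*\equiv P_m+r(m)p.
\end{equation}
Writing $x=x^++x^-$, we have $R(x,z)=-Q(x^-)_v$, and hence
\[(\xi_m-G_m)(z)=\sum_{\substack{Q(x)=m\\x^-\neq0}}\varphi(x)\Gamma\bigl(0,-4\pi yQ(x^-)_v\bigr)
-r(m)(\log4\pi y+\gamma)-G_m^*.\]

Let $J_i$ be attached to the admissible $f$ of Proposition \ref{prop:choice}, and let
$\Xi_i=\Xi(\tau,z)$. The series $E$ of Theorem \ref{thm:limit} and the first function of
Proposition \ref{prop:Xi} differ by a constant of positive weight. So $a_0=-\varphi_i(0)$.
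In $\Xi_i+J_i$ the terms with $\beta$ cancel. Lift $p$ to $\R$ and put
\[\mathcal N:=\sum_{0\neq x\in V^-}\varphi^-(x)\Gamma\bigl(0,-4\pi yQ(x)_v\bigr)q^{\Tr Q(x)}
-\varphi^-(0)(\log4\pi y+\gamma+p).\]
This function does not depend on $i$. Since
$\sum_{m\gg0}r(m)q^{\Tr m}=\varphi^-(0)\vartheta_i-\varphi_i(0)$,
Theorem \ref{thm:limit} and (\ref{eq:PG}) give
\[\Xi_i+J_i=\vartheta_i\,\mathcal N+\Phi_i,\]
where $\Phi_i$ is a holomorphic $q$-series with real coefficients and
\[\Phi_i\equiv\varphi_i(0)(\kappa_n+p)-\sum_{m\gg0}P_mq^{\Tr m}.\]
By (\ref{eq:geom}), $\rho(\Phi_i)-\varphi_i(0)\rho(\delta)$ is a modular form of weight $gk$.

Now we eliminate $\mathcal N$. The function
\[\Psi:=\vartheta_2(\Xi_1+J_1)-\vartheta_1(\Xi_2+J_2)=\vartheta_2\Phi_1-\vartheta_1\Phi_2\]
is holomorphic and has weight $g(n+k)$. The modular forms of a given weight on $\Gamma(N)$
have a basis with rational coefficients. Hence
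$\rho(\Psi)=\vartheta_2\rho(\Phi_1)-\vartheta_1\rho(\Phi_2)$ also has weight $g(n+k)$.
As $\varphi_2(0)=0$, it follows that $\varphi_1(0)\rho(\delta)\vartheta_2$ has weight $g(n+k)$.
But $\vartheta_2$ is a non-zero form of weight $gn$, and $\varphi_1(0)\neq0$.
Therefore $\rho(\delta)=0$.
\end{proof}

\subsection{Applications}
The first application is the analogue of Kronecker's formula integrated over the modular curve.
It isolates a single derivative $L^{(v)}(-n,\eta^{n+1})$.

\begin{cor}\label{cor:mean}
Some power $\omega_X^{\,r}$, $r\geq1$, has a rational section $s$ over $\Qb$ whose divisor is
a combination of special divisors. For every such $s$, the mean of $\log\|s\|^2$ over $X$ is congruent to
\[r\bigl(p+(n+1)(2Z_n+H_n)\bigr).\]
\end{cor}
\begin{proof}
If $\cL$ were not in the span of the $Z(m)$ for some $\varphi$ with $\varphi(0)\neq0$,
then (\ref{eq:YZZ}) would give a non-zero constant of positive weight. This proves the existence.
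By (\ref{eq:height}), the mean of $-\log\|\cdot\|^2$ for the corresponding section of $\cL$ is
$\mathbf h(X)-\mathbf h'=-p-\kappa_n$. Now use (\ref{eq:L}).
\end{proof}

The second application is spectral. Recall that the Quillen metric on $\det H^*(X,\mathcal O_X)$
is the $L^2$-metric corrected by the holomorphic analytic torsion. We normalize it as in \cite{GS92}.

\begin{cor}
There is an absolute constant $c_0$ with the following property. If $n=2$ and $s$ is a
$\Qb$-rational generator of $\det H^*(X,\mathcal O_X)$, then
\[-\log\|s\|_{\mathrm{Quillen}}^2\equiv\chi(X,\mathcal O_X)
\biggl(\frac12\,\frac{\zeta_F^{(v)}(-1)}{\zeta_F(-1)}
+\frac34\,\frac{L^{(v)}(-2,\eta)}{L(-2,\eta)}+c_0\biggr).\]
\end{cor}
\begin{proof}
The Chern forms of $X$ are $c_1=-3\Omega$ and $c_2=3\Omega^2$, so $\chi(X,\mathcal O_X)=\deg X$.
By the arithmetic Riemann--Roch theorem \cite{GS92}, the left side is
$-\frac1{24}\hat c_1(\omega_X)\hat c_2(X)$ plus an absolute constant times $\deg X$.

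On a special curve $X'$, the cotangent bundle of $X$ is the orthogonal holomorphic sum of
$\omega_{X'}=\cL^2(p)$ and the conormal bundle, which is $\cL(p)$ by (\ref{eq:L}).
So $\hat c_2(X)$ has degree $(2\mathbf h'+3p)\deg X'$ on $X'$.
Computing with the section of Corollary \ref{cor:mean}, we get
\[\hat c_1(\cL)\hat c_2(X)=\bigl(2\mathbf h'+3p+3(\mathbf h(X)-\mathbf h')\bigr)\deg X.\]
Since $\omega_X=\cL^3(2p)$, this gives
\[\hat c_1(\omega_X)\hat c_2(X)=(9\mathbf h(X)-3\mathbf h'+15p)\deg X
=-(6\kappa_1+9\kappa_2)\deg X.\]
The corollary follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} R.~Andreasson, R.~J.~Berman,
Canonical heights, periods and the Hurwitz zeta function, arXiv:2406.19785.
\bibitem{AMRT} A.~Ash, D.~Mumford, M.~Rapoport, Y.-S.~Tai,
Smooth Compactifications of Locally Symmetric Varieties, 2nd ed., Cambridge Univ.\ Press, 2010.
\bibitem{BCG} N.~Bergeron, P.~Charollois, L.~E.~Garc\'ia,
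Transgressions of the Euler class and Eisenstein cohomology of $\mathrm{GL}_N(\Z)$,
Jpn.\ J.\ Math., 15 (2020).
\bibitem{BH} J.~H.~Bruinier, B.~Howard,
Arithmetic volumes of unitary Shimura varieties, arXiv:2105.11274.
\bibitem{CN} P.~Cassou-Nogu\`es,
Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques,
Invent.\ Math., 51 (1979), 29--59.
\bibitem{CL} P.~Charollois, Y.~Li,
Harmonic Maass forms associated to real quadratic fields, arXiv:1612.03351.
\bibitem{ES} S.~Ehlen, S.~Sankaran,
On two arithmetic theta lifts, Compos.\ Math., 154 (2018).
\bibitem{GS90} H.~Gillet, C.~Soul\'e,
Arithmetic intersection theory, Publ.\ Math.\ IH\'ES, 72 (1990), 93--174.
\bibitem{GS92} H.~Gillet, C.~Soul\'e,
An arithmetic Riemann--Roch theorem, Invent.\ Math., 110 (1992), 473--543.
\bibitem{Guo} Z.~Guo,
Modular heights of unitary Shimura varieties II: arithmetic generating series of divisors,
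arXiv:2606.18579.
\bibitem{Hor} F.~H\"ormann,
The Geometric and Arithmetic Volume of Shimura Varieties of Orthogonal Type,
CRM Monograph Series, Vol.~35, Amer.\ Math.\ Soc., 2014.
\bibitem{Kalvin} V.~Kalvin,
Spectral determinants of the Bolza surface and the Klein quartic, arXiv:2608.01611.
\bibitem{Kudla} S.~Kudla,
Central derivatives of Eisenstein series and height pairings,
Ann.\ of Math., 146 (1997), 545--646.
\bibitem{KRY} S.~Kudla, M.~Rapoport, T.~Yang,
Modular Forms and Special Cycles on Shimura Curves, Princeton Univ.\ Press, 2006.
\bibitem{Kuhn} U.~K\"uhn,
Generalized arithmetic intersection numbers, J.\ Reine Angew.\ Math., 534 (2001), 209--236.
\bibitem{Liu} Y.~Liu,
Arithmetic theta lifting and $L$-derivatives for unitary groups, I,
Algebra Number Theory, 5 (2011), 849--921.
\bibitem{MR} V.~Maillot, D.~R\"ossler,
Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs,
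Math.\ Res.\ Lett., 9 (2002), 715--724.
\bibitem{Sczech} R.~Sczech,
Eisenstein group cocycles for $\mathrm{GL}_n$ and values of $L$-functions,
Invent.\ Math., 113 (1993), 581--616.
\bibitem{Shintani} T.~Shintani,
On evaluation of zeta functions of totally real algebraic number fields at non-positive integers,
J.\ Fac.\ Sci.\ Univ.\ Tokyo, 23 (1976), 393--417.
\bibitem{Weil} A.~Weil,
Adeles and Algebraic Groups, Birkh\"auser, 1982.
\bibitem{Yam06} S.~Yamamoto,
Hecke's integral formula for quadratic extensions of a number field, arXiv preprint, 2006.
\bibitem{Yam10} S.~Yamamoto,
On Shintani's ray class invariant for totally real number fields, arXiv:0805.4282.
\bibitem{Yoshida} H.~Yoshida,
Absolute CM-Periods, Amer.\ Math.\ Soc., 2003.
\bibitem{Yuan} X.~Yuan,
Modular heights of quaternionic Shimura curves, arXiv:2205.13995.
\bibitem{YZZ} X.~Yuan, S.-W.~Zhang, W.~Zhang,
The Gross--Kohnen--Zagier theorem over totally real fields,
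Compos.\ Math., 145 (2009), 1147--1162.
\end{thebibliography}
\end{document}
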